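\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\DeclareMathOperator{\bw}{bw}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\dens}{dens}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}

\title{Approximating the Bandwidth of Planar Graphs\\ Below the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that, for every $\epsilon\in(0,1]$, the bandwidth of an $n$-vertex planar graph can be approximated within a factor $O(1/\epsilon^2)$ in randomized time $O_\epsilon(2^{n^\epsilon})$. The previous time bound for a constant factor was $2^{\tilde O(\sqrt n)}$, even for trees. The result holds for every class that excludes an induced minor, with a ratio that does not depend on the class. Every constant ratio is known to be NP-hard for trees. Our theorem implies that, under the randomized Exponential Time Hypothesis, no ratio tending to infinity is NP-hard for any of these classes. The proof has three main ingredients: a local sparsification lemma that contracts sets instead of deleting vertices, a dynamic program that places the dense regions at all scales simultaneously, and a scheduling argument under which the losses from different levels of recursion add instead of multiplying.
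\end{abstract}

\section{Introduction}

This paper studies how quickly one can find a nearly optimal blowup of a path that contains a given graph.\footnote{Graphs are finite, simple and undirected. We write $\N:=\{0,1,\dots\}$ and $\N_1:=\{1,2,\dots\}$. Logarithms are binary, and $\tilde O$ hides polylogarithmic factors.} The \emph{bandwidth} of an ordering $v_1,\dots,v_n$ of $V(G)$ is the maximum of $|i-j|$ over the edges $v_iv_j$, and $\bw(G)$ is the least bandwidth of an ordering. Up to a factor of $2$, this is the least $b$ such that $G$ is a subgraph of the \emph{$b$-blowup} of a path, in which each vertex becomes a $b$-clique and consecutive cliques are completely joined.

\subsection{Planar Graphs}

Distel, Dujmovi\'c, Joret, Micek, Morin and Wood~\cite{fans} proved that deleting $\tilde O(\sqrt n)$ vertices from a planar graph brings its bandwidth down to $\tilde O(\sqrt n)$. They first reduce the \emph{local density}, which measures the number of vertices in a ball relative to its radius. They then apply the theorem of Feige~\cite{feige} and Rao~\cite{rao} that local density determines bandwidth up to a polylogarithmic factor. Local density cannot give a constant factor, even for trees~\cite{FT}. So we ask: how much time does a constant-factor approximation require?

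Feige and Talwar~\cite{FT} gave an approximation scheme for trees and planar graphs that runs in time $2^{\tilde O(\sqrt n)}$ for any fixed accuracy. We show that the exponent $1/2$ can be replaced by any positive constant.

\begin{thm}\label{planar}
For every $\epsilon\in(0,1]$ there is a randomized algorithm that, given an $n$-vertex planar graph $G$, runs in time $O_\epsilon(2^{n^\epsilon})$ and with probability at least $1/2$ returns an ordering of bandwidth $O(\epsilon^{-2})\cdot\bw(G)$.
\end{thm}

\subsection{Optimality}

Dubey, Feige and Unger~\cite{DFU} proved that approximating bandwidth within any constant factor is NP-hard, already for caterpillars (trees whose vertices of degree at least $3$ lie on one path). Theorem~\ref{planar} is a converse to their result. Let $\epsilon^*(\alpha)$ be the infimum of those $\epsilon$ for which planar graphs have a randomized $\alpha$-approximation running in time $O(2^{n^\epsilon})$.

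\begin{cor}\label{eth}
Assume that 3-SAT with $N$ variables has no randomized $2^{o(N)}$-time algorithm.
\begin{enumerate}
\item[(a)] $\epsilon^*(\alpha)>0$ for every constant $\alpha$, and $\epsilon^*(\alpha)=O(1/\sqrt\alpha)$ as $\alpha\to\infty$.
\item[(b)] If $\alpha(n)\to\infty$, then approximating the bandwidth of planar graphs within $\alpha(n)$ is not NP-hard.
\end{enumerate}
\end{cor}

\begin{proof}
A polynomial-time reduction from 3-SAT produces graphs with at most $N^c$ vertices, for some constant $c$. So an NP-hard ratio cannot be achieved in time $O(2^{n^\epsilon})$ with $\epsilon<1/c$. Part (a) follows from this, \cite{DFU} and Theorem~\ref{planar}. For (b), Theorem~\ref{planar} achieves the ratio $\alpha(n)$ for every fixed $\epsilon$ and all large $n$.
\end{proof}

Under this hypothesis, then, the ratio in Theorem~\ref{planar} must tend to infinity as $\epsilon\to0$. We do not know whether the rate $\epsilon^{-2}$ is best possible.

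\subsection{Excluded Induced Minors}

A graph $H$ is an \emph{induced minor} of $G$ if there are disjoint non-empty connected sets $S_i\subseteq V(G)$, for $i\in V(H)$, such that an edge joins $S_i$ and $S_j$ exactly when $ij\in E(H)$. Every proper minor-closed class excludes an induced minor. So do many dense classes, including string graphs, disk graphs and chordal graphs. Our main theorem covers all of these.

\begin{thm}\label{main}
There is a randomized algorithm that takes $h,J\in\N_1$ and a graph $G$ on $n\ge4$ vertices excluding some $h$-vertex graph as an induced minor, runs in time
\[
\exp\Big(\big(h+n^{1/J}+(\log n)^J\big)^{O(1)}\Big),
\]
and with probability at least $1/2$ returns an ordering of bandwidth $O(J^2)\cdot\bw(G)$. The implicit constants are absolute.
\end{thm}

Theorem~\ref{planar} follows by taking $h=5$ and $J=\Theta(1/\epsilon)$. Since $h$ affects only the running time, the same conclusion holds whenever $h=n^{o(1)}$. We leave open whether it holds for all graphs.

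\subsection{Previous Results}

Table~\ref{tab} compares Theorem~\ref{main} with earlier approximation algorithms. The closest result is that of Feige and Talwar. To our knowledge, no constant ratio was known in time $2^{n^{1/2-c}}$ for any $c>0$, even for trees.

\begin{table}[ht]
\centering
\caption{Approximation algorithms for bandwidth. Here $\delta$, $\epsilon$ and the excluded graph are fixed.}
\label{tab}
\smallskip
\begin{tabular}{llll}
\toprule
class & ratio & time & reference\\
\midrule
all graphs & $\log^3n\,(\log\log n)^{O(1)}$ & polynomial & \cite{DV}\\
planar & $O(\log^3n)$ & polynomial & \cite{rao}\\
trees & $O(\log^{5/2}n)$ & polynomial & \cite{gupta}\\
caterpillars & $O(\log n/\log\log n)$ & polynomial & \cite{FT}\\
\midrule
all graphs & $4k-1$ & $2^{n/k}n^{O(1)}$ & \cite{CKPW}\\
trees, planar & $1+\delta$ & $2^{\tilde O(\sqrt n)}$ & \cite{FT}\\
excluded induced minor & $O(\epsilon^{-2})$ & $O(2^{n^\epsilon})$ & Theorem~\ref{main}\\
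\bottomrule
\end{tabular}
\end{table}

Two recent results concern other parts of the trade-off between time and accuracy. The preprint~\cite{ordering} computes bandwidth exactly in time $2^{o(n)}$. Chudnovsky, Lokshtanov and Nevo~\cite{CLN} give a fixed-parameter algorithm whose ratio is doubly exponential in $\bw(G)$.

\section{Proof Techniques}

We use the following two results.

\begin{thm}[Saxe~\cite{saxe}]\label{saxe}
In time $n^{k^{O(1)}}$ one can find an ordering of bandwidth at most $k$, if one exists.
\end{thm}

\begin{thm}[Awerbuch and Peleg~\cite{AP}]\label{cover}
Given a graph on at most $n$ vertices and $D\ge1$, one can find in polynomial time a family of vertex sets of diameter $O(D\log n)$ such that every closed ball of radius $D$ lies in one of the sets, and every vertex lies in $O(\log n)$ of them.
\end{thm}

We now sketch the proof of Theorem~\ref{main}. Let $b=\bw(G)$ and $K\approx n^{1/J}$. Call a ball of radius $x$ \emph{heavy} if it has at least $bx/K^{O(1)}$ vertices. An optimal ordering passes only $K^{O(1)}$ disjoint heavy balls of each radius at a time. So a dynamic program in the style of~\cite{saxe,FT} can locate each vertex, down to the first scale at which its surroundings become light. At that scale the graph splits into small, well-separated cells, which we place independently using a linear program. This is done in Section~\ref{coarse-section}, the only place where the excluded induced minor matters.

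A light region may still hide much smaller heavy regions. The local sparsification lemma of~\cite{fans} would delete vertices to destroy them, but we must order every vertex. In Section~\ref{sparse-section} we contract them instead. The quotient is light at all smaller scales, so a random perturbation spreads it out evenly (Section~\ref{smooth-section}). Each contracted set is then treated recursively, to depth at most $J$.

Substituting these layouts into one another would multiply the losses. However, each contracted set has a thin boundary, so its layout can begin with a long and nearly empty \emph{stem}. While its stem is being read, the set can wait in a queue at almost no cost. Section~\ref{schedule-section} schedules the sets so that at most $J$ of them run at once, each costing $O(Jb)$.

\paragraph{Conventions.}
Let $\ell:=\max\{\ell_0,\lceil\log n\rceil\}$, where $\ell_0$ is a sufficiently large absolute constant. In Sections~\ref{sparse-section}--\ref{schedule-section}, implicit constants are absolute and independent of $\ell_0$. Let $K$ be the least power of $2$ with
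\[
K\ge\max\{h+1,\ n^{1/J},\ \ell^{20J}\}.
\]
Our algorithm takes time $2^{K^{O(1)}}$. Components can be ordered separately, and Theorem~\ref{saxe} handles $\bw(G)\le K^{30}$. We try every value of $b$, abandon runs that fail or exceed the time bound, and keep the best ordering. So we assume throughout that $G$ is connected and that
\[
K^{30}\le b=\bw(G)<n .
\]
The letter $F$ denotes a connected induced subgraph of $G$, with distance function $d$ and \emph{open} balls $B(v,x):=\{u:d(u,v)<x\}$. Pointwise minima and maxima of $L$-Lipschitz functions are $L$-Lipschitz. An $L$-Lipschitz function $g$ on a subset of $V(F)$ has the $L$-Lipschitz extension $v\mapsto\min_u(g(u)+L\,d(u,v))$, by McShane's formula.

\section{Local Sparsification by Contraction}\label{sparse-section}

For $\eta\ge1$, an \emph{$\eta$-gauge} on $F$ is a $1$-Lipschitz function $r:V(F)\to[1,\infty)$ such that
\[
|B(v,r(v))|\le\eta\, r(v)\qquad\text{for every }v.
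\]
Nothing is required of smaller balls. The maximum and the minimum of two $\eta$-gauges are $\eta$-gauges. To construct gauges, consider a $1$-Lipschitz function $\varphi:V(F)\to\N$ and $s\in\N_1$, and put
\[
\mathcal E(\varphi,s):=\sum_{u:\ \varphi(u)<s}\frac1{s-\varphi(u)} .
\]

\begin{lem}\label{cone}
If $\eta\ge1$ and $\mathcal E(\varphi,s)\le\eta/2$, then $\max\{1,s-\varphi\}$ is an $\eta$-gauge. For each $\rho\in\{1,\dots,n\}$, some integer $s\in(\rho,2\rho]$ satisfies $\mathcal E(\varphi,s)\le2\ell\,|\{u:\varphi(u)<2\rho\}|/\rho$.
\end{lem}

\begin{proof}
If $z:=s-\varphi(v)>1$, then every $u\in B(v,z)$ has $0<s-\varphi(u)<2z$. Hence $|B(v,z)|\le2z\,\mathcal E(\varphi,s)\le\eta z$. For the second statement, sum over the $\rho$ values of $s$. Each $u$ with $\varphi(u)<2\rho$ contributes at most $1+\frac12+\dots+\frac1\rho\le2\ell$.
\end{proof}

For $Z\subseteq V(F)$ and $y\in\N$, let $Z_y$ be the set of vertices of $Z$ at distance at most $y$ from $V(F)\setminus Z$. Say that $Z$ is \emph{$\eta$-thin} in $F$ if $|Z_y|\le\eta y$ for all $y$. The \emph{quotient} of a partition of $V(F)$ into connected parts is the graph obtained by contracting each part.

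\begin{lem}\label{contract}
Let $r$ be an $\eta$-gauge on $F$, and let $\lambda:=\ell^6\eta$ and $\delta:=4/\ell^5$. In polynomial time one can partition $V(F)$ into connected parts, with quotient $Q$, such that:
\begin{enumerate}
\item[(a)] Every part $Z$ is $2\lambda$-thin. If $|Z|\ge2$, then $|Z|\le\eta\max r$, and $r>1$ on $Z$.
\item[(b)] Let $v\in Z$ and $x\in\N_1$ with $x\le r(v)/10$. The parts at distance at most $x$ from $Z$ in $Q$, apart from one largest part, have total size at most $\lambda x$.
\item[(c)] For every $L$-Lipschitz function $g$ on $F$ one can compute a $3L$-Lipschitz function $\hat g$ on $Q$ such that $g(v)-L\delta r(v)\le\hat g(Z)\le g(v)$ whenever $v\in Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Define
\[
\ex(Z):=\max_{y\in\N}\big(|Z_y|-\lambda y\big)\ge0,\qquad \Psi(Z):=\tfrac\lambda2\diam(F[Z])+\ex(Z).
\]
Start with the partition into singletons. For $x\in\N_1$ with $x\le r(v)/10$, the \emph{merge at $(v,x)$} takes all parts at distance at most $x$ from the part of $v$ in the current quotient, and replaces them by their union $Z^*$. Its \emph{gain} $e$ is $|Z^*|$ minus the size of a largest merged part. As long as possible, perform a merge of one of two types:
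\begin{enumerate}
\item[(1)] $e>\lambda x$;
\item[(2)] $x=1$, and the part $Z$ containing $v$ has $\ex(Z)>\lambda$.
\end{enumerate}
Each merge reduces the number of parts. We maintain two invariants.

\emph{First invariant: $\Psi(Z)\le2|Z|\log|Z|$ for every part $Z$.}
The diameter of $F[Z^*]$ is at most $2x$ plus the sum of the diameters of the merged parts. Also, $\ex(Z^*)\le\ex(Z')+e$, where $Z'$ is a largest merged part. So a merge of type (1) increases the sum of $\Psi$ by at most $\lambda x+e\le2e$.

Consider a merge of type (2). If $Z$ is not a largest merged part, then $e\ge|Z|\ge\ex(Z)>\lambda$, so the merge also has type (1). Otherwise, since $Z^*$ contains every neighbour of $Z$, we have $Z^*_y\cap Z\subseteq Z_{y-1}$ for $y\ge1$. Hence $\ex(Z^*)\le\ex(Z)-\lambda+e$, and the sum of $\Psi$ increases by at most $e$.

In every merge, at least $e$ vertices see the size of their part double. So the sum of $|Z|\log|Z|$ increases by at least $e$, which proves the invariant. In particular,
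\begin{equation}\label{diam}
\diam(F[Z])\le4\ell|Z|/\lambda=\delta|Z|/\eta .
\end{equation}

\emph{Second invariant: every part $Z$ with $|Z|\ge2$ lies in $B(p,r(p))$ for some $p\in Z$ with $r(p)\ge10$.}
Suppose that this holds for the current partition. By \eqref{diam}, every part containing a vertex $u$ has diameter at most $2\delta r(u)$. We deduce the following.
\begin{quote}
$(*)$ If $Z^0,\dots,Z^x$ is a path in the quotient, $v\in Z^0$ and $x\le r(v)/10$, then every vertex of these parts is within distance $x+\delta r(v)$ of $v$.
\end{quote}
Indeed, by induction on $x$, each $Z^j$ contains a vertex within distance $j+\delta r(v)\le r(v)/8$ of $v$. So $Z^j$ has diameter at most $4\delta r(v)$, and it lies in $B(v,r(v))$. The parts on the path therefore have total size at most $\eta r(v)$. By \eqref{diam} their diameters sum to at most $\delta r(v)$, which proves $(*)$. By $(*)$, a merge at $(v,x)$ preserves the invariant, with $p=v$.

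At the end of the process, (b) holds because no merge of type (1) is possible. No merge of type (2) is possible at any $(p,1)$ as above. So every part has $\ex(Z)\le\lambda$ and is $2\lambda$-thin. The rest of (a) follows from the second invariant.

For (c), write $d_Q(u,v)$ for the distance between the parts of $u$ and $v$. We claim that
\begin{equation}\label{quot}
d(u,v)\le3d_Q(u,v)+\delta r(v).
\end{equation}
Walk from $v$ along a shortest path of $Q$ towards $u$. At the current vertex $v'$, if more than $r(v')/10$ edges remain, move $x:=\max\{1,\lfloor r(v')/10\rfloor\}$ edges forward. We can arrive at a vertex within distance $2x$ of $v'$. This follows from $(*)$ if $r(v')\ge10$; otherwise the part of $v'$ is a singleton. When at most $r(v')/10$ edges remain, apply $(*)$ and $r(v')\le r(v)+d(v,v')$. This gives \eqref{quot}. Now $\hat g(Z):=\min_u\big(g(u)+3L\,d_Q(u,Z)\big)$ satisfies (c).
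\end{proof}

\section{Smoothing}\label{smooth-section}

For $g:V(F)\to\R$ and $\sigma:V(F)\to[1,\infty)$, define
\[
\dens_{g,\sigma}(t):=\sum_{v:\ |g(v)-t|\le\sigma(v)}\frac1{\sigma(v)} .
\]
Up to a factor of $2$, this is the density obtained by smearing each vertex $v$ over an interval of radius $\sigma(v)$. The next lemma realizes this density by a Lipschitz function on the quotient. Its moment calculation is modelled on Feige's count of the $k$-sets that fall in a short interval~\cite{feige}; see also~\cite[Appendices A and B]{fans}.

\begin{lem}\label{smooth}
Let $r\le n$ be an $\eta$-gauge on $F$, let $Q$ be given by Lemma~\ref{contract}, and let $\sigma:=\max\{1,r/\ell^4\}$. Let $g:V(F)\to[0,n]$ be $O(1)$-Lipschitz. In polynomial time one can sample an $O(1)$-Lipschitz function $f$ on $Q$ such that $|f(Z)-g(v)|\le\sigma(v)/2$ whenever $v\in Z$. With probability at least $1-n^{-10}$, every $m\ge1$ and every interval $I$ with distinct integer endpoints satisfy
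\[
\sum_{Z:\ |Z|\le m,\ f(Z)\in I}|Z|\ \le\ O\Big(\int_I\dens_{g,\sigma}\Big)+\ell^{13}\eta|I|+\ell^3m .
\]
\end{lem}

\begin{proof}
Take $\hat g$ and $\hat r$ from Lemma~\ref{contract}(c), and let $a:=\hat r/(8\ell^4)$. For each power of two $s\in[1,n]$, apply Theorem~\ref{cover} to $Q$ with $D=\ell^2s$. This gives a family $\mathcal C_s$ of sets of diameter $O(\ell^3s)$. For $C\in\mathcal C_s$, let
\[
\varphi_{s,C}(Z):=\min\Big\{1,\ \frac{d_Q(Z,V(Q)\setminus C)}{\ell^2s}\Big\},
\]
and choose $\xi_{s,C}$ uniformly in $[0,1]$, all independently. Write $\|t\|$ for the distance from $t$ to $\Z$, and define
\[
A_s:=\min\{s,\max\{0,a-s\}\},\qquad
f:=\hat g+\sum_s 2A_s\,\Big\|\sum_{C\in\mathcal C_s}\xi_{s,C}\,\varphi_{s,C}\Big\| .
\]
The inner sum is $O(1/(\ell s))$-Lipschitz, so each of the $O(\ell)$ outer summands is $O(1/\ell)$-Lipschitz. Thus $f$ is $O(1)$-Lipschitz. For $v\in Z$,
\[
|f(Z)-g(v)|\le2a(Z)+O(r(v)/\ell^5)\le\sigma(v)/2 .
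\]
We use the following property twice. Suppose that $s\le a(Z)/2$, and choose $C\in\mathcal C_s$ with $\varphi_{s,C}(Z)=1$. Conditioned on all variables except $\xi_{s,C}$, the value $f(Z)$ is uniform on an interval of length $s$.

Fix $m$ and $I$, and let $X$ be the sum in the statement. For $v\in Z$ we have
\[
\Pr(f(Z)\in I)=O\big(|I\cap[g(v)-\sigma(v),g(v)+\sigma(v)]|/\sigma(v)\big).
\]
If $\sigma(v)>100$, this follows by taking $s\in(a(Z)/4,a(Z)/2]$. Otherwise, either the probability is zero or the intersection has length at least $1/2$. Summing over $v$ gives $\E X=O(\int_I\dens_{g,\sigma})$.

Let $k:=20\ell$. Fix parts $Z^1,\dots,Z^j$ with $1\le j<k$, and condition on $f(Z^1),\dots,f(Z^j)\in I$. This event depends only on those $\xi_{s,C}$ for which $C$ contains some $Z^i$. Consider another part $Z$, at distance $x\ge1$ from the nearest $Z^i$.

If $x>\hat r(Z)/40$, then $f(Z)$ is independent of the event. Indeed, every set that influences $f(Z)$ contains $Z$ and has diameter $O(\ell^3a(Z))<x$. Such parts contribute at most $\E X$ to the conditional expectation of $X$.

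If $x\le\hat r(Z)/40$, then the conditional probability that $f(Z)\in I$ is at most $2\ell^4|I|/x$. This is trivial for $x<\ell^4$. Otherwise take $s\in(x/(2\ell^4),x/\ell^4]$. Then $s\le a(Z)/2$, and no set of $\mathcal C_s$ contains both $Z$ and some $Z^i$, so the property above applies.

Group these remaining parts by a nearest $Z^i$ and by the power of two $x'$ with $x'/2<x\le x'$. For a non-empty group, $x'\le\hat r(Z^i)/10$, because $\hat r$ is $3$-Lipschitz. By Lemma~\ref{contract}(b), the group contributes at most $m+\lambda x'\cdot4\ell^4|I|/x'$. There are $O(k\ell)$ groups, and the parts $Z^i$ themselves contribute at most $km$. So the conditional expectation of $X$ is at most $\E X+\Delta$, where $\Delta=O(\ell^2m+\ell^{12}\eta|I|)$.

Expanding $X^k$ one factor at a time gives $\E X^k\le(\E X+\Delta)^k$. By Markov's inequality, $X\le2(\E X+\Delta)$ with probability at least $1-2^{-20\ell}$. Only $O(n^3)$ pairs $(m,I)$ need to be considered, so a union bound completes the proof.
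\end{proof}

\section{Coarse Layouts}\label{coarse-section}

This section proves the following lemma.

\begin{lem}\label{coarse}
Let $F$ have $m$ vertices. In time $2^{K^{O(1)}}$, with probability at least $1-n^{-10}$, one can find a $(b/K^{30})$-gauge $r$ on $F$ and an $O(1)$-Lipschitz function $g$ on $F$, both with values in $[0,O(1+m/b)]$, such that
\[
\dens_{g,\sigma}=O(Jb)\quad\text{everywhere, where }\sigma:=\max\{1,r/K\}.
\]
\end{lem}

\subsection{Well-Separated Cells}

We begin with a separator lemma. The idea of finding an induced minor by sampling well-distributed paths is due to Korhonen and Lokshtanov~\cite{KL}. Bonnet, Le, Pilipczuk and Pilipczuk~\cite{BLPP} used it to find separators covered by few balls.

\begin{lem}\label{cells}
Let $r$ be a $(b/K^{30})$-gauge on $F$, let $R\ge1$, and let $A\subseteq V(F)$ satisfy $|A|=O(bR)$ and $r\le4R$ on $A$. In polynomial time one can partition $A$ into a set $X$ and a family of \emph{cells} such that $X$ and every cell have size $O(bR/K^3)$, and $d(u,v)\ge r(u)/200$ whenever $u$ and $v$ lie in different cells.
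\end{lem}

\begin{proof}
Make each vertex of $A$ with $r<100$ a cell by itself. Let $F'$ be the subgraph induced by $\{v:r(v)\ge100\}$, and give each edge $uv$ of $F'$ the length $100/\max\{r(u),r(v)\}\le1$. Until the last paragraph of this proof, distances refer to these lengths and balls are closed.

A path with $k$ edges starting at $v$ has length at least $100k/(r(v)+k)$. So if its length is at most $14$, then $k<r(v)$. Hence every ball of radius $7$ contains at most $4bR/K^{30}$ vertices of $A$.

Let $D:=K^5$, and let $\emptyset\ne A'\subseteq A\cap V(F')$. We first find a set $S$, covered by $O(K^{15})$ balls of radius $6$, such that no ball of radius $D$ in $F'-S$ contains more than $\frac23|A'|$ vertices of $A'$.

Put $\gamma:=1/(7K^4D)$ and start with $S=\emptyset$. In round $i$, suppose that a ball of radius $D$ in $F'-S$, with centre $c_i$, contains a set $A_i\subseteq A'$ with $|A_i|>\frac23|A'|$. For each $v\in A_i$, fix a path $P_i(v)$ in $F'-S$ from $c_i$ to $v$ of length at most $D$. Call a vertex \emph{$i$-popular} if at least $\gamma|A'|$ of these paths come within distance $2$ of it in $F'$. Add all $i$-popular vertices to $S$. Note that $c_i$ is one of them.

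Take a maximal set of $i$-popular vertices at pairwise distance greater than $6$. Each path comes within distance $2$ of at most $2D$ of them. So there are at most $2D/\gamma=O(K^{14})$ of them, and their balls of radius $6$ cover the $i$-popular vertices.

It remains to show that there are at most $h$ rounds. Suppose not. Let $H$ be the excluded graph with a dominant vertex added, on the vertex set $\{1,\dots,h+1\}$. For each edge $e=ij$ of $H$, independently choose $v_e$ uniformly from $A_i\cap A_j$, a set of size at least $|A'|/3$.

Let $i<j$, and let $e\ni i$ and $e'\ni j$ be distinct edges. Condition on $v_{e'}$. The path $P_j(v_{e'})$ has no $i$-popular vertex, and it is covered by at most $2D$ balls of radius $1$ centred on it. So $P_i(v_e)$ comes within distance $1$ of it with probability at most $6D\gamma$. There are at most $K^4$ such pairs of paths. Hence, for some choice of the $v_e$, all these pairs are disjoint and non-adjacent.

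For each edge $e=ij$ with $i<j$, truncate $P_i(v_e)$ just before its first vertex on $P_j(v_e)$. The truncated path still contains $c_i$, since $c_i$ is $i$-popular. Let $S_i$ be the union of the resulting paths $P_i(v_e)$ over $e\ni i$. The sets $S_i$ show that $H$ is an induced minor of $G$, a contradiction.

Next we split $A'$ by standard ball growing. Discard its vertices within distance $1$ of $S$. There are $O(bR/K^{15})$ of them. While a vertex $v$ of $A'$ remains, let $N(x)$ be the set of remaining vertices within distance $x$ of $v$ in $F'-S$. Some integer $x\le D$ satisfies $|N(x+1)|\le(1+K^{-4})|N(x)|$. Remove $N(x)$ as a new set, and discard $N(x+1)\setminus N(x)$. The new sets have size at most $\frac23|A'|$, and they are at pairwise distance greater than $1$ in $F'$. In total, at most $|A'|/K^4+O(bR/K^{15})$ vertices are discarded.

Starting from $A\cap V(F')$, recursively split every set of size greater than $bR/K^3$. The recursion has $O(\ell)$ levels, and $O(K^3)$ sets are split on each level. So the set $X$ of discarded vertices has size $O(bR/K^3)$. The final sets are the remaining cells.

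Finally, suppose that distinct $u,v\in A\setminus X$ satisfy $d(u,v)<r(u)/200$ in $F$. Then $r(u)>200$, so a shortest path between them lies in $F'$ and has length less than $1$ there. Thus $u$ and $v$ are in the same cell.
\end{proof}

\subsection{Sketches}

We now fix the objects used to prove Lemma~\ref{coarse}. Let $\eta:=b/K^{30}$, and let $2^q$ be the least power of two that is at least $\max\{4,m/b\}$. Cutting an optimal ordering of $F$ into groups of $b$ gives a $1$-Lipschitz function $f^*:V(F)\to\{0,\dots,2^q\}$ that takes each value at most $b$ times. The algorithm does not know $f^*$.

Let $r$ be the maximum of the constant $1$ and all functions $s-d(p,\cdot)$, where $p\in V(F)$, $s\in\{1,\dots,2^q\}$ and $\mathcal E(d(p,\cdot),s)\le\eta/2$. By Lemma~\ref{cone}, $r$ is an $\eta$-gauge, and
\begin{equation}\label{heavy}
|B(v,2\rho)|>\frac{\eta\rho}{4\ell}\qquad\text{for every integer $\rho$ with }r(v)\le\rho\le2^{q-1}.
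\end{equation}

For $2\le i\le q$, let $N_i$ be a maximal subset of $\{v:r(v)\le2^{i-2}\}$ with pairwise distances at least $2^i$. A \emph{node of level $i$} is a pair $(p,i)$ with $p\in N_i$. Distinct nodes $(p,i)$ and $(p',i')$ are \emph{linked} if $|i-i'|\le1$ and $d(p,p')\le3\cdot2^{\min\{i,i'\}}$.

For a vertex $v$, define $i(v)$ by $4r(v)\le2^{i(v)}<8r(v)$. For $i(v)\le i\le q$, fix a node $a_i(v)$ of level $i$ at distance less than $2^i$ from $v$. Then $a_i(v)$ and $a_{i+1}(v)$ are linked. Similarly, every node of level $i<q$ is linked to a node of level $i+1$.

Suppose that $\pi$ assigns to each node of level $i$ a position in $2^i\Z\cap[0,2^q]$. Extend it to vertices by setting $\pi(v):=\pi(a_{i(v)}(v))$ if $i(v)\le q$, and $\pi(v):=0$ otherwise. A \emph{block} is a pair $\beta=(\tau,t)$, where $\tau\in\{1,K,K^2,\dots\}$, $\tau\le2^q$, and $t$ is a multiple of $R:=K\tau$. There are at most $J+1$ values of $\tau$. Let
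\[
V_\beta:=\{v:\ \tau/4\le r(v)\le4R,\ |\pi(v)-t|\le500R\}.
\]
We call $\pi$ a \emph{sketch} if the following conditions hold, where $k:=32\ell K^{30}$.
\begin{enumerate}
\item[(S1)] At most $k$ nodes of any one level have the same position.
\item[(S2)] Linked nodes of levels $i$ and $i'$ have positions differing by at most $5\cdot2^{\min\{i,i'\}}$.
\item[(S3)] For each block $\beta$ there is a random function $\phi:V_\beta\to\Z$ that is $1$-Lipschitz for $d$ and satisfies $|\phi-\pi|\le16r$, such that any $\tau$ consecutive integers receive at most $b\tau$ vertices in expectation.
\end{enumerate}

\begin{clm}\label{sketch}
A sketch exists and can be found in time $2^{K^{O(1)}}$. Given a sketch, the functions in (S3) can be sampled in polynomial time.
\end{clm}

\begin{proof}
Let $\pi(p,i):=2^i\lfloor f^*(p)/2^i\rfloor$. Then (S2) holds. Also $|f^*-\pi|\le16r$, so $\phi=f^*$ witnesses (S3). The nodes $(p,i)$ with a common position have disjoint balls $B(p,2^{i-1})$, and $f^*$ takes at most $2^{i+1}$ values on the union of these balls. Now \eqref{heavy}, with $\rho=2^{i-2}$, gives (S1).

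For a given $\pi$, condition (S3) is a linear program of polynomial size in the variables $z(v,j):=\Pr(\phi(v)\le j)$. We require $z(v,\cdot)$ to be a distribution function with the prescribed support. We also impose the expectation bounds and the inequalities $z(u,j)\le z(v,j+d(u,v))$. Conversely, from any solution we obtain a suitable $\phi$ by choosing one uniform $\zeta\in(0,1)$ and setting $\phi(v):=\min\{j:z(v,j)\ge\zeta\}$.

To find $\pi$, introduce a variable $A(i,a)$ for each level $i$ and position $a$. Its value is a set of at most $k$ nodes of level $i$. Impose the following constraints.
\begin{enumerate}
\item[(i)] Each node of level $q$ occurs in exactly one of $A(q,0)$ and $A(q,2^q)$.
\item[(ii)] If a node occurs in $A(i,a)$, then each node linked to it, of level $i'$ say, occurs in exactly one of the sets $A(i',a')$ with $|a'-a|\le5\cdot2^{\min\{i,i'\}}$.
\item[(iii)] For each block $(\tau,t)$, no node occurs twice among the sets $A(i,a)$ with $\tau\le2^i\le32R$ and $|a-t|\le500R$, and the linear program determined by these sets is feasible.
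\end{enumerate}
The sets in (iii) determine $V_\beta$ and the restriction of $\pi$ to $V_\beta$.

Constraints (i) and (ii) force each node to occur exactly once, by downward induction on the level. Indeed, a node of level $i<q$ is linked to a node of level $i+1$. Every occurrence of the former is within $5\cdot2^i$ of the unique occurrence of the latter, and there is exactly one such occurrence. So the solutions are precisely the sketches.

Associate with $A(i,a)$ the interval of radius $500K2^i$ centred at $a$. For each constraint, the intervals of its variables have a common point: $0$ for (i), $a$ for (ii), and $t$ for (iii). Every point lies in $O(K\ell)$ intervals. Sweep the line from left to right, and store all assignments to the current variables that extend to satisfy the constraints seen so far. Each variable has at most $(n+1)^k$ values, so this takes time $n^{O(kK\ell)}=2^{K^{O(1)}}$.
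\end{proof}

From now on, fix any sketch $\pi$.

\begin{clm}\label{base}
There is a $120$-Lipschitz function $\bar\pi$ on $F$ with $\pi-120r\le\bar\pi\le\pi$.
\end{clm}

\begin{proof}
Given $u$ and $v$, let $i$ be least with $i\ge i(u)$, $i\ge i(v)$ and $2^i\ge d(u,v)$. Then $2^i\le8(d(u,v)+r(v))$. If $i\le q$, then $a_i(u)$ and $a_i(v)$ are equal or linked. Applying (S2) along the chains of nodes leading to them gives $|\pi(u)-\pi(v)|\le15\cdot2^i$. This bound is trivial if $i>q$. Hence
\[
|\pi(u)-\pi(v)|\le120(d(u,v)+r(v)),
\]
and we may take $\bar\pi(v):=\min_u(\pi(u)+120\,d(u,v))$.
\end{proof}

\subsection{Rounding: Proof of Lemma~\ref{coarse}}

Let $g^-:=\bar\pi-16r$ and $g^+:=\bar\pi+200r$. Consider a block $\beta=(\tau,t)$ with $V_\beta\ne\emptyset$. By (S3), $|V_\beta|=O(bR)$. So Lemma~\ref{cells} partitions $V_\beta$ into a set $X_\beta$ and cells.

For each cell, independently choose a function $\phi$ as in (S3), a uniform $\xi\in[0,\tau]$, and a uniform $\theta\in[1,2]$. On that cell define
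\begin{equation}\label{ramp}
\psi_\beta:=\phi+\xi+1000\max\big\{0,\ r-\theta R,\ |\bar\pi-t|-\theta R,\ \theta\tau/2-r\big\}.
\end{equation}
Note that $g^-\le\phi+\xi\le\bar\pi+140r$. Let $g_\beta:=\min\{\psi_\beta,g^+\}$ on $V_\beta\setminus X_\beta$, and let $g_\beta:=g^+$ outside $V_\beta$.

\begin{clm}
The function $g_\beta$ is $O(1)$-Lipschitz on $V(F)\setminus X_\beta$.
\end{clm}

\begin{proof}
Since $|g_\beta-\bar\pi|\le200r$, it suffices to consider $u$ and $v$ with $d(u,v)<\min\{r(u),r(v)\}/200$. If both are in $V_\beta$, then they are in the same cell, and \eqref{ramp} is $O(1)$-Lipschitz there. If neither is in $V_\beta$, then $g_\beta=g^+$ at both. So let $u\in V_\beta$ and $v\notin V_\beta$. There are three cases.
\begin{itemize}
\item If $r(v)>4R$, then $r(u)>3R$, so $r(u)-\theta R>r(u)/3$.
\item If $r(v)<\tau/4$, then $r(u)<\tau/3$, so $\theta\tau/2-r(u)>r(u)/2$.
\item Otherwise $|\pi(v)-t|>500R$. Then $|\bar\pi(v)-t|>20R$, so $|\bar\pi(u)-t|-\theta R>15R>r(u)$.
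\end{itemize}
In each case $\psi_\beta(u)>g^+(u)$, so again $g_\beta=g^+$ at both vertices.
\end{proof}

Extend $g_\beta$ to $X_\beta$ by McShane's formula, and truncate it to lie between $g^-$ and $g^+$. Let $g:=\min_\beta g_\beta$. This function is $O(1)$-Lipschitz.

For every vertex $v$ there is a block with $\tau\le r(v)\le R$ and $|\bar\pi(v)-t|\le R$. For this block, $v\in V_\beta$ and the maximum in \eqref{ramp} is zero. So either $v\in X_\beta$ or $g_\beta(v)<g^+(v)$. Consequently, every vertex $v$ can be \emph{charged} to a block $\beta$ with $v\in V_\beta$ such that either $v\in X_\beta$ or $g(v)=\psi_\beta(v)$.

To bound $\dens_{g,\sigma}$ it suffices to bound, for each integer $s$, the sum of $1/\sigma(v)$ over all $v$ with $|g(v)-s|\le2\sigma(v)$. Every such $v$ satisfies
\begin{equation}\label{near}
|\pi(v)-s|\le400r(v).
\end{equation}
So these vertices are charged to $O(1)$ blocks for each $\tau$, and to $O(J)$ blocks in total. We show that each block contributes $O(b)$.

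On $V_\beta$ we have $\tau/(4K)\le\sigma\le4\tau$. Hence $X_\beta$, and likewise each cell, contributes at most
\[
O(bR/K^3)\cdot4K/\tau=O(b/K).
\]
Let $\Sigma$ be the sum of $1/\sigma(v)$ over all $v\in V_\beta\setminus X_\beta$ that satisfy \eqref{near} and $|\psi_\beta(v)-s|\le2\sigma(v)$. We bound $\E\Sigma$ according to which term attains the maximum in \eqref{ramp}.
\begin{itemize}
\item For the first term, use the randomness of $\xi$. The vertex $v$ contributes at most $(4/\tau)\Pr(|\phi(v)-s|\le9\tau)$. By (S3), the total is $O(b)$.
\item For the second and third terms, use the randomness of $\theta$. Each of the $O(bR)$ vertices contributes $O(1/R)$.
\item For the fourth term, each vertex contributes $O(1/\tau)$, again by the randomness of $\theta$. This term can attain the maximum only if $r(v)\le\tau$. Then \eqref{near} gives $|\phi(v)-s|\le416\tau$ for every $\phi$. By (S3), there are $O(b\tau)$ such vertices.
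\end{itemize}
Thus $\E\Sigma=O(b)$. The cells contribute independently, and each contributes $O(b/K)$. By Chernoff's bound, $\Sigma=O(b)$ with probability at least $1-2^{-K}$. A union bound over the polynomially many relevant pairs $(\beta,s)$ gives $\dens_{g,\sigma}=O(Jb)$ with the required probability.

Finally, $r\le2^q$ and $|g|=O(2^q)$. Translating $g$ to make it non-negative completes the proof of Lemma~\ref{coarse}.\qed

\section{Scheduling: Proof of Theorem~\ref{main}}\label{schedule-section}

\subsection{Plans}

Let $m_0:=b/K^3$, $w:=b/K^9$ and $\eta_j:=\ell^{8j}b/K^{11}$. Thus $\eta_j\le b/K^{10}$ for $j\le J$. Let $W:=cJb$, where $c$ is a sufficiently large absolute integer.

\begin{lem}\label{plan}
Let $j<J$, and let $U\subseteq V(G)$ be connected and $\eta_j$-thin in $G$, with $|U|>m_0$. In time $2^{K^{O(1)}}$, with probability at least $1-2n^{-10}$, one can find a \emph{plan} for $U$. This is a partition of $U$ into connected parts, each with a \emph{position} in $\N_1$, such that:
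\begin{enumerate}
\item[(P1)] Adjacent parts have positions differing by $O(1)$. Every vertex of $U$ with a neighbour outside $U$ is a singleton part with position at most $2$.
\item[(P2)] Every non-singleton part is $\eta_{j+1}$-thin in $G$ and has size at most $|U|/K$.
\item[(P3)] For every $m\ge1$, the parts of size at most $m$ in any $x$ consecutive positions have total size at most $Wx+\ell^3m$.
\item[(P4)] Call the positions up to $K^4|U|/b$ the \emph{stem}. Within the stem, (P3) holds with $w$ in place of $W$. Moreover, if position $x$ is in the stem, then all the parts in the first $x$ positions have total size at most $wx$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F:=G[U]$ and $Y:=\lceil K^6|U|/b\rceil$, so that $K^3\le Y\le n/2$. Let $r_0$ and $g_0$ be given by Lemma~\ref{coarse}. Their values are $O(K^3|U|/b)$, which is less than $Y/4$. The function $r_1:=\max\{1,\ell^4r_0/K\}$ is a $(b/K^{29})$-gauge, and hence an $\eta_j$-gauge.

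Let $y(v)$ be the distance in $G$ from $v$ to $V(G)\setminus U$. If $U\ne V(G)$, then $y$ is a $2\eta_j$-gauge on $F$, because $U$ is $\eta_j$-thin. If $U=V(G)$, then $y\equiv\infty$, and it drops out of the minima below. By Lemma~\ref{cone}, some integer $s\in(Y,2Y]$ has $\mathcal E(y,s)\le4\ell\eta_j$. Define
\[
r:=\min\{y,\max\{r_1,s-y\}\},\qquad g:=\min\{y,\ Y/2+g_0\}.
\]
Then $r\le2Y$ is an $\eta$-gauge with $\eta:=8\ell\eta_j$. Apply Lemmas~\ref{contract} and~\ref{smooth} to $r$ and $g$, and give each part $Z$ the position $\lceil f(Z)\rceil$. Here $\sigma=\max\{1,r/\ell^4\}\le\min\{y,Y/4\}\le g$. Hence
\begin{equation}\label{half}
g(v)/2\le f(Z)\le3g(v)/2\qquad\text{for }v\in Z .
\end{equation}

A vertex with a neighbour outside $U$ has $y=r=g=1$. So (P1) follows from Lemma~\ref{contract}(a), \eqref{half} and the Lipschitz property of $f$.

A non-singleton part therefore has no neighbour outside $U$. So it is thin in $G$ with the same parameter as in $F$, namely $16\ell^7\eta_j\le\eta_{j+1}$. Its size is at most $2\eta Y\le|U|/K$. This proves (P2).

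On $\{y\ge s\}$ we have $g=Y/2+g_0$ and $\sigma=\max\{1,r_0/K\}$. These vertices contribute $O(Jb)$ to $\dens_{g,\sigma}$, and they contribute nothing on $[0,Y/8]$. On $\{y<s\}$ we have $r\ge\min\{y,s-y\}$. So the other vertices contribute at most
\[
\ell^4\sum_{v:\ y(v)<s}\Big(\frac1{y(v)}+\frac1{s-y(v)}\Big)=O(\ell^5\eta_j)
\]
at any point. The stem lies in $[0,Y/8]$, and $\ell^{15}\eta_j\le w$. Thus Lemma~\ref{smooth} gives (P3) and the first statement of (P4).

Finally, suppose that $v$ lies in a part with position at most $x\le Y/8$. By \eqref{half}, $g(v)\le2x<Y/2$, so $y(v)=g(v)\le2x$. There are at most $2\eta_jx\le wx$ such vertices.
\end{proof}

Apply Lemma~\ref{plan} to $V(G)$ with $j=0$, and then recursively to every part of size greater than $m_0$. Call the sets that receive a plan \emph{pieces}. A piece at depth $j$ has size at most $n/K^j$, so $j<J$ as required. There are at most $n^2$ pieces, so all plans are found with probability at least $1/2$. Assume that this happens.

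\subsection{The Schedule}

The \emph{items} of a piece are its child pieces, together with the individual vertices of its parts of size at most $m_0$. Each item has the position of its part, and the items are listed in order of position.

To \emph{release} a vertex is to append it to the output ordering. To release a piece is to make it \emph{waiting}, with a \emph{counter} equal to $0$. A waiting piece may later become \emph{running}. A released piece is \emph{active} until all its items have been released, after which it is neither waiting nor running. There are three actions on an active piece.
\begin{itemize}
\item \emph{Advance}: increase the counter by $1$, and release all remaining items at that position.
\item \emph{Push}: release the next item, and set the counter to one less than its position.
\item \emph{Start}: change the piece from waiting to running.
\end{itemize}
Initially $V(G)$ is running, with counter $0$. The schedule proceeds in \emph{rounds} of two steps.
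\begin{enumerate}
\item Advance every piece that is active at the beginning of the round.
\item Repeat the following until this step has output $4JW$ vertices or no piece is active. Let $Z$ be a smallest waiting piece. If $Z$ exists and $|Z|\le|U|/K$ for every running piece $U$, then start $Z$. Otherwise, push the smallest running piece.
\end{enumerate}
This takes polynomial time and outputs every vertex exactly once. The sizes of the running pieces decrease by factors of at least $K$, so at most $J$ pieces run at any moment. It remains to control the waiting pieces.

For $m\in\{n,n/2,n/4,\dots\}$ with $m>m_0$, say that a piece has \emph{class $m$} if its size lies in $(m/2,m]$. There are at most $\ell$ classes, and the pieces of one class are disjoint. Let
\[
\nu(m):=K\ell^{6i},\qquad\text{where }i:=1+\lfloor\log_K(n/m)\rfloor\le J .
\]
Note that $2\ell\,\nu(m)\le K^2$.

\begin{clm}\label{wait}
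For each class $m$:
\begin{enumerate}
\item[(a)] at any moment, at most $\nu(m)\max\{1,b/m\}$ pieces of class $m$ are waiting;
\item[(b)] each piece $Z$ of class $m$ is waiting during at most $K^4|Z|/b$ rounds.
\end{enumerate}
\end{clm}

We first record what (b) implies. A waiting piece $Z$ is never pushed, so its counter stays within its stem. By (P4), the items it releases while waiting have total size at most
\begin{equation}\label{leak}
wK^4|Z|/b=|Z|/K^5 .
\end{equation}
In particular, it stops waiting only by being started.

\begin{proof}[Proof of Claim~\ref{wait}]
We use downward induction on $m$, and write $\nu:=\nu(m)$. Call a piece \emph{small} if its size is at most $m$. Consider a moment at which a small piece is waiting. Let the \emph{period} be the longest sequence of consecutive actions, ending at this moment, after each of which some small piece is waiting. Suppose that the period meets $T$ rounds.

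No small piece is waiting just before the period. During the period, only small pieces are started. After its first action, only pieces of size less than $Km$ are pushed. Let $M$ be the total size of the following pieces.
\begin{enumerate}
\item[(i)] The pieces of size less than $Km$ that are running when the period begins. Their total size is at most $2Km$.
\item[(ii)] The small piece released by the first action, if that action is a push. Its size is at most $m$.
\item[(iii)] The small pieces released in the period by advancing running pieces of size at least $Km$. There are at most $J$ such running pieces, and each advances through at most $T$ consecutive positions. By (P3), the total size is at most $J(WT+\ell^3m)$.
\item[(iv)] The small pieces released in the period by waiting pieces of size greater than $m$.
\end{enumerate}
Every small piece released in the period is contained in one of these pieces, by induction along the period. The same is therefore true of every vertex output by a push in the period.

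We now bound (iv). By the induction hypothesis and \eqref{leak}, the waiting pieces involved are all still waiting at the end of the period, so (a) applies to them together.

Those of size at most $K^3m$ have total size at most $K^2\max\{K^3m,b\}=K^5m$. By \eqref{leak}, they contribute at most $m$.

Each of the others has a class $m'>K^3m>b$, and $\nu(m')\le\nu/\ell^6$ for such a class. So there are at most $\nu/\ell^5$ of them. By (P4), they contribute at most
\[
(\nu/\ell^5)(wT+\ell^3m)\le bT+\nu m/\ell^2 .
\]

Since $\nu\ge K\ell^6$ and $W\ge b$, adding these bounds gives
\[
M\le2JWT+2\nu m/\ell^2 .
\]
On the other hand, at least $T-2$ rounds lie entirely within the period, and each of them outputs $4JW$ vertices by pushes. So $4JW(T-2)\le M$. It follows that
\[
T\le4+\frac{\nu m}{\ell^2JW}\le\frac{K^4m}{2b},\qquad M\le8JW+\frac{4\nu m}{\ell^2},
\]
where we used $K^3m>b$. A piece of class $m$ that is waiting now began to wait within the period, so the first bound proves (b). The number of waiting pieces of class $m$ is at most
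\[
2M/m\le O(J^2)\,b/m+8\nu/\ell^2\le\nu\max\{1,b/m\},
\]
which proves (a).
\end{proof}

We now complete the proof of the main result.

\begin{proof}[Proof of Theorem~\ref{main}]
First we show that each round outputs $O(JW)$ vertices. Step~2 outputs at most $4JW$. The vertices output in Step~1 come from three sources.
\begin{itemize}
\item The running pieces output at most $J(W+\ell^3m_0)$ vertices, by (P3).
\item At most $K^2$ pieces of size greater than $b$ are waiting, by Claim~\ref{wait}. By (P4), they output at most $K^2(w+\ell^3m_0)\le b$ vertices.
\item The other waiting pieces have total size at most $K^2b$, by Claim~\ref{wait}. By \eqref{leak}, they output at most $b$ vertices.
\end{itemize}

Next we show that the ends of any edge $uv$ are output within $O(1)$ rounds of each other. Let $U$ be the smallest piece containing both ends. By (P1), $u$ and $v$ belong to distinct items of $U$ whose positions differ by $O(1)$. The counter of $U$ never decreases, and it increases in every round that begins with $U$ active. So these two items are released within $O(1)$ rounds of each other.

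Suppose that the item containing $u$ is a piece $Z$. Then $u$ has a neighbour outside $Z$. By (P1), $u$ is output at most two rounds after $Z$ is released. The same holds for $v$.

The output ordering therefore has bandwidth $O(JW)=O(J^2b)$. The total running time is $2^{K^{O(1)}}$, as claimed.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AP} B.~Awerbuch and D.~Peleg. Sparse partitions. In \emph{Proc.\ FOCS}, 1990.
\bibitem{BLPP} \'E.~Bonnet, H.~Le, Ma.~Pilipczuk and Mi.~Pilipczuk. Coarse balanced separators in fat-minor-free graphs. arXiv:2604.11318, 2026.
\bibitem{CLN} M.~Chudnovsky, D.~Lokshtanov and E.~Nevo. Forbidden subgraphs of graphs with low bandwidth. arXiv:2609.01949, 2026.
\bibitem{CKPW} M.~Cygan, \L.~Kowalik, M.~Pilipczuk and M.~Wykurz. Exponential-time approximation of hard problems. arXiv:0810.4934, 2008.
\bibitem{fans} M.~Distel, V.~Dujmovi\'c, G.~Joret, P.~Micek, P.~Morin and D.~R.~Wood. Planar graphs in blowups of fans. \emph{Advances in Combinatorics}, 2026:1. arXiv:2407.05936.
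\bibitem{DFU} C.~Dubey, U.~Feige and W.~Unger. Hardness results for approximating the bandwidth. \emph{J.\ Comput.\ Syst.\ Sci.}, 77, 2011.
\bibitem{DV} J.~Dunagan and S.~Vempala. On Euclidean embeddings and bandwidth minimization. In \emph{Proc.\ RANDOM--APPROX}, 2001.
\bibitem{feige} U.~Feige. Approximating the bandwidth via volume respecting embeddings. \emph{J.\ Comput.\ Syst.\ Sci.}, 60:510--539, 2000.
\bibitem{FT} U.~Feige and K.~Talwar. Approximating the bandwidth of caterpillars. \emph{Algorithmica}, 55, 2009.
\bibitem{gupta} A.~Gupta. Improved bandwidth approximation for trees and chordal graphs. \emph{J.\ Algorithms}, 40, 2001.
\bibitem{KL} T.~Korhonen and D.~Lokshtanov. Induced-minor-free graphs: separators, subexponential algorithms, and improved hardness results. In \emph{Proc.\ SODA}, 2024.
\bibitem{rao} S.~Rao. Small distortion and volume preserving embeddings for planar and Euclidean metrics. In \emph{Proc.\ SoCG}, 1999.
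\bibitem{saxe} J.~B.~Saxe. Dynamic-programming algorithms for recognizing small-bandwidth graphs in polynomial time. \emph{SIAM J.\ Algebraic Discrete Methods}, 1, 1980.
\bibitem{ordering} \emph{Subexponential algorithms for vertex-ordering problems}. Preprint, arXiv:2612.48266.
\end{thebibliography}

\end{document}
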